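# Nonlinear instability of spectrally stable periodic waves of KdV-type equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Johnson proved that the small periodic traveling waves of $u_t+(-\Lambda^\alpha u+u^{p+1})_x=0$ are spectrally stable when $\alpha>1$ and $1\le p<p^*(\alpha)$. We prove that all of these waves are nonlinearly unstable under localized perturbations, with the single exception of the KdV equation $(\alpha,p)=(2,1)$. The perturbations are compactly supported and arbitrarily small in every $H^r(\mathbb R)$, and no phase modulation removes the instability. The result extends to general analytic nonlinearities. The mechanism is an explosive resonance among three neutral Bloch waves.

## 1. Introduction

### 1.1 The problem and previous results

Consider
$$u_t+(-\Lambda^\alpha u+f(u))_x=0,\qquad \Lambda=|\partial_x|,\quad x\in\mathbb R. \tag{1.1}$$
Throughout, $\alpha>1$ and $\beta=\alpha+1$.

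Let $f$ be real analytic near $\bar u$, let $k_0>0$, and put $c=f'(\bar u)-k_0^\alpha$. For small $(a,b)$ there are traveling waves $P_{a,b}(k_{a,b}(x-ct))$ whose even, $2\pi$-periodic profiles solve
$$-k_{a,b}^\alpha\Lambda^\alpha P-cP+f(P)=f(\bar u)-c\bar u+b,\qquad P_{a,b}=Q_b+a\cos x+O(a^2),$$
with $Q_0=\bar u$ and $k_{0,b}^\alpha=f'(Q_b)-c$. They are analytic in $(a,b)$ with values in every $H^r$, and satisfy $P_{-a,b}=P_{a,b}(\cdot+\pi)$ and $k_{-a,b}=k_{a,b}$. This is standard bifurcation from a simple eigenvalue. For $f=u^{p+1}$, $\bar u=1$, $k_0^\alpha=p$, these are the waves of [J, Theorem A.1].

After passing to the moving frame and rescaling, $P=P_{a,b}$ is a steady solution of
$$u_t=\partial_x(\Lambda^\alpha u-F(u)),\qquad F(u)=k_{a,b}^{-\alpha}(f(u)-cu). \tag{1.2}$$
Localized perturbations create phase shifts that vary in space. Stability is therefore measured by a modulated distance, such as
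$$d(u)=\inf_{\psi}\Big(\|u-P(\cdot+\psi(\cdot))\|_{L^2(\mathbb R)}+\|\psi'\|_{L^2(\mathbb R)}\Big).$$

The best previous results are as follows.

- **Spectral stability.** For $f=u^{p+1}$, Johnson [J] proved that small waves are spectrally stable if $1\le p<p^*(\alpha)$ and spectrally unstable if $p>p^*(\alpha)$, where
$$p^*(\alpha)=\frac{2^\alpha(3+\alpha)-4-2\alpha}{2+2^\alpha(\alpha-1)}.$$
The case $\alpha=2$ is due to Haragus and Kapitula [HK].
- **Linear stability.** For $\alpha=2$ and general $f$, Audiard, Rodrigues and Sun [ARS] proved modulated linear stability and dispersive decay for small waves satisfying the Benjamin–Feir stability condition. This extends Rodrigues [R].
- **Nonlinear instability.** Jin, Liao and Lin [JLL] proved that spectral instability implies nonlinear instability in the unmodulated $L^2$ norm.
- **Nonlinear stability.** Bukieda and de Rijk [BdR] proved that the periodic waves of KdV are nonlinearly stable. In particular, $\sup_{t\geq 0} d(u(t))\lesssim\|u(0)-P\|_{H^2(\mathbb R)}$ for small smooth perturbations. Their proof uses a higher conserved quantity of KdV.

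These results leave open whether spectrally stable waves of the non-integrable equations (1.1) are nonlinearly stable. We show that small waves typically are not.

### 1.2 Results

**Definition.** A $2\pi$-periodic steady solution $P$ of (1.2) is *explosively unstable* if there are $\delta,\ell,\tau_*>0$ and, for every large $T$, a real $v_T\in C_c^\infty(\mathbb R)$ such that:

1. $\|v_T\|_{H^r(\mathbb R)}\le C_rT^{-1/12}$ for every $r$;
2. the solution with $u(0)=P+v_T$ exists in $P+H^\infty(\mathbb R)$ up to time $t_T=T-\tau_*$;
3. on every interval $I\subset[-T^{4/3},T^{4/3}]$ of length $\ell$,
$$\|u(t_T,\cdot+2\pi)-u(t_T,\cdot)\|_{L^2(I)}\ge\delta .$$

Since $\|u(\cdot+2\pi)-u\|_{L^2}\le2\|u-P(\cdot+\psi)\|_{L^2}+2\pi\|P'\|_\infty\|\psi'\|_{L^2}$, property 3 gives
$$d(u(t_T))\gtrsim T^{2/3}.$$
It also gives
$$\inf_{y\in\mathbb R}\|u(t_T)-P(\cdot+y)\|_{L^2(0,\ell+2\pi)}\ge\delta/2 .$$
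Thus both modulated stability and local orbital stability, the two properties proved for KdV in [BdR], fail.

**Theorem A.** *Let $f=u^{p+1}$, $\alpha>1$, $1\le p<p^*(\alpha)$ and $(\alpha,p)\ne(2,1)$. For all sufficiently small $(a,b)$ with $a\ne0$, the spectrally stable wave $P_{a,b}$ is explosively unstable.*

Together with [BdR], this decides nonlinear stability under small Sobolev perturbations throughout Johnson's stability region: it holds only for KdV.

For general $f$, put
$$F_j=\frac{f^{(j)}(\bar u)}{k_0^\alpha},\qquad G=\frac1{2^\alpha-1},\qquad E=\frac2\beta-G,$$
$$\mathfrak B=EF_2^2-F_3,\qquad \mathcal T_0=F_4+2\Big(G-\frac1\beta\Big)F_2F_3+\frac{\alpha-2}{\beta}EF_2^3 .$$

**Theorem B.** *Assume the Benjamin–Feir stability condition $\mathfrak B>0$. Assume also that either*

- *$\mathcal T_0\ne0$, or*
- *$F_2\neq0$ and $\alpha>2$ is not an even integer.*

*Then for all sufficiently small $(a,b)$ with $a\neq0$, the wave $P_{a,b}$ is spectrally stable and explosively unstable.*

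For $\alpha=2$, the condition $\mathfrak B>0$ is the hypothesis of [ARS], and $\mathcal T_0=F_4$. Hence the linearly asymptotically stable small waves of [ARS] are nonlinearly unstable whenever $f$ is analytic and $f''''(\bar u)\neq0$. The only $f$ with $f''''\equiv0$ are those of the integrable Gardner family.

We do not treat the threshold $\mathfrak B=0$, and our perturbations are not small in $L^1$.

### 1.3 Method

We find three neutral Bloch waves whose amplitudes formally obey
$$\dot A_1=\bar A_2\bar A_3,\qquad \dot A_2=\bar A_1\bar A_3,\qquad \dot A_3=\bar A_1\bar A_2 .$$
Such explosive triads are classical in plasma and fluid physics [CRS, CA]. We follow the localized solution $A_j=(\mu^2x^2-t)^{-1}$ from amplitude $1/T$ up to a fixed amplitude.

Sections 2–4 prove an instability criterion for waves of any amplitude. As in Grenier's method [G], we construct an approximate solution of high order. We add the phases as independent variables, as in geometric optics [JMR]. The growth is only algebraic, so the error estimate must lose no more than a fixed power of time. The main obstacles are the Jordan block at zero Bloch frequency and the derivative in the nonlinearity.

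Sections 5–7 verify the criterion for small waves. The coupling constant of the triad turns out to be a five-wave interaction coefficient. The vanishing of such coefficients is a known test of integrability [ZOOC].

## 2. An instability criterion

In Sections 2–4, $P$ is any smooth, even, nonconstant, $2\pi$-periodic steady solution of (1.2), and $F$ is analytic near its range. On $\mathbb T=\mathbb R/2\pi\mathbb Z$, let $\langle g,h\rangle$ be the mean of $\bar gh$. Put $\mathsf d=-i\partial_x$ and
$$L_\xi=|\xi+\mathsf d|^\alpha-F'(P),\qquad M_\xi=i(\xi+\mathsf d)L_\xi,\qquad \sigma(k)=k|k|^\alpha .$$
The Bloch operators $M_\xi$ have compact resolvent, and $M_0P'=M_0^*1=M_0^*P=0$. The matrix of $-iM_\xi$ in the Fourier basis is real, so the spectrum of $M_\xi$ is symmetric about $i\mathbb R$.

Suppose $\xi\notin\mathbb Z$ and $M_\xi\varphi=i\omega\varphi$, where $i\omega\in i\mathbb R$ is algebraically simple. Then $\varphi^*=(\xi+\mathsf d)^{-1}\varphi$ is an adjoint eigenfunction, so the *action* $\langle\varphi^*,\varphi\rangle$ is real and nonzero. A multiple of $\varphi$ has real Fourier coefficients, so $|\varphi|^2$ is even.

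Write $\gamma(u)=\langle P',u\rangle/\langle P',P'\rangle$. We make four hypotheses. The first expresses linear stability modulo phase.

**(H1)** There is a measurable family of symmetric operators $S_\xi$, $|\xi|\le\frac12$, such that, uniformly in $\xi$,
$$\operatorname{Re}\langle S_\xi u,M_\xi u\rangle=0,\qquad \langle S_\xi u,u\rangle\simeq\|u-\gamma(u)P'\|_{H^{\alpha/2}}^2+\xi^2|\gamma(u)|^2 .$$
Moreover, for each real $r$, the operator $S_\xi-|\xi+\mathsf d|^\alpha$ is uniformly bounded on $H^r$, and $\|S_\xi P'\|_{H^r}\lesssim|\xi|$.

**(H2)** The eigenvalue $0$ of $M_0$ has algebraic multiplicity three.

**(H3)** There are real $\xi_j,\omega_j$, $j=1,2,3$, with $\sum\xi_j=\sum\omega_j=0$ and with $1,\xi_1,\xi_2$ rationally independent, such that $i\omega_j$ is a simple eigenvalue of $M_{\xi_j}$. The eigenfunctions $\varphi_j$ have actions of the same sign, and
$$\Gamma:=\langle1,F''(P)\varphi_1\varphi_2\varphi_3\rangle\neq0 .$$

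Put $\boldsymbol\xi=(\xi_1,\xi_2)$, $\boldsymbol\omega=(\omega_1,\omega_2)$, $e_1=(1,0)$, $e_2=(0,1)$, $e_3=(-1,-1)$, and
$$\mathcal K=\{m\in\mathbb Z^2: im\cdot\boldsymbol\omega\in\operatorname{spec}M_{m\cdot\boldsymbol\xi}\}\ \supset\ \mathcal K_0=\{0,\pm e_1,\pm e_2,\pm e_3\}.$$

**(H4)** If $m\in\mathcal K\setminus\mathcal K_0$, then the eigenvalue $im\cdot\boldsymbol\omega$ is simple, and $m\pm e_j\notin\mathcal K$ for $j=1,2,3$.

**Theorem C.** *Under (H1)–(H4), $P$ is explosively unstable.*

The actions are quadratic in the $\varphi_j$ and have the same sign, while $\Gamma$ is trilinear. We may therefore rescale the $\varphi_j$ so that
$$\langle\varphi_j^*,\varphi_j\rangle=-i\bar\Gamma,\qquad j=1,2,3. \tag{2.1}$$

**The lifted equation.** We start at time $-T$ and set
$$\tau=-t,\qquad\mu=T^{-4/3}\le\tau^{-4/3},\qquad\rho=\tau+X^2 .$$
We look for solutions of the form
$$u(t,x)=U(t,x,\boldsymbol\xi x+\boldsymbol\omega t,\mu x), \tag{2.2}$$
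where $U(t,\cdot)$ is a function of $(z,\theta,X)\in\mathbb G=\mathbb T\times\mathbb T^2\times\mathbb R$. Let $(n,m,\eta)$ be the dual variables, and put
$$D_0=\partial_z+\boldsymbol\xi\cdot\partial_\theta,\qquad D=D_0+\mu\partial_X,\qquad\zeta=n+m\cdot\boldsymbol\xi+\mu\eta .$$
Let $\mathcal D$ be the Fourier multiplier $i\sigma(\zeta)$. If $U-P(z)\in H^\infty(\mathbb G)$, then (2.2) solves (1.2) provided
$$\mathcal R(U):=(\partial_t+\boldsymbol\omega\cdot\partial_\theta)U-\mathcal DU+DF(U)=0 .$$
All constants below are independent of $T$.

## 3. The approximate solution

**Proposition 3.1.** *There is $c_0\in\mathbb R$ such that, with*
$$\Theta=2\operatorname{Re}\sum_j\varphi_j(z)e^{ie_j\cdot\theta}+c_0P'(z),$$
*the following holds. For each $N$ there is $\tau_0$ such that, for each $T>\tau_0$, there is a smooth real $U$ on $[-T,-\tau_0]\times\mathbb G$ with*
$$\|U-P-\rho^{-1}\Theta\|_{H^r}\le C_{N,r}\tau^{-4/3},\qquad\|\mathcal R(U)\|_{H^r}\le C_{N,r}\tau^{-N}\qquad\text{for all } r.$$

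**Proof.**

*Step 1: linear algebra.* Let $\mathcal P$ be the space of real finite sums $h=\sum_m h_m(z)e^{im\cdot\theta}$ with smooth coefficients. For $h\in\mathcal P$ and $c\in\mathbb R$, put
$$\mathcal L(h,c)=\sum_m(im\cdot\boldsymbol\omega-M_{m\cdot\boldsymbol\xi})h_m\,e^{im\cdot\theta}+cP' .$$
For $m\in\mathcal K\setminus\{0\}$, fix eigenfunctions $\varphi_m$ with $\varphi_{-m}=\bar\varphi_m$ and $\varphi_{e_j}=\varphi_j$. Define the resonant amplitudes $\pi h=(\pi_mh)_{m\in\mathcal K}$ by
$$\pi_mh=\frac{\langle\varphi_m^*,h_m\rangle}{\langle\varphi_m^*,\varphi_m\rangle}\quad(m\ne0),\qquad\pi_0h=(\langle1,h_0\rangle,\langle P,h_0\rangle).$$
Then $\pi\mathcal L=0$, and we have two further facts.

(a) If $\pi g=0$, then $\mathcal L(h,c)=g$ has a solution with $\pi h=0$. It depends linearly on $g$, and boundedly in every $H^r$ on each harmonic.

(b) There are linear maps $A\mapsto\Phi A\in\mathcal P$ and $A\mapsto c(A)\in\mathbb R$, defined on $\pi\mathcal P$, with $\mathcal L(\Phi A,c(A))=0$ and $\pi\Phi A=A$. The map $\Phi$ preserves harmonics, and $c(A)$ depends only on $A_0$.

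For $m\neq0$, these facts are the Fredholm alternative, with $(\Phi A)_m=A_m\varphi_m$.

For $m=0$, the functionals $\langle1,\cdot\rangle$ and $\langle P,\cdot\rangle$ vanish on the spectral complement of the generalized kernel of $M_0$. They are therefore independent on the generalized kernel, and by (H2) their common null space there is spanned by $P'$. This gives (a). It also shows that $M_0$ maps the generalized kernel into the span of $P'$, which gives (b).

Let $\mathcal E\cong\mathbb C^3$ be the amplitudes supported on $\{\pm e_j\}$, and let $\mathbf e=(1,1,1)\in\mathcal E$. Put
$$\mathcal N(h,c)=c\,\partial_zh+\tfrac12D_0(F''(P)h^2).$$
Let $\mathcal N'$ be its derivative at $(\Phi\mathbf e,0)$, and define the real-linear map
$$\mathsf KA=-\pi\mathcal N'(\Phi A,c(A)).$$

We compute $\mathsf K$ in three cases.

- If $A$ is supported outside $\mathcal K_0$, then $\mathsf KA=0$ by (H4).
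- If $A$ is supported at $0$, then $\mathsf KA\in\mathcal E$.
- Let $A\in\mathcal E$. The zero harmonic of $\mathcal N'(\Phi A,0)$ is odd in $z$, because each $|\varphi_j|^2$ is even, so $\pi_0$ annihilates it. Its harmonics outside $\mathcal K_0$ are not in $\mathcal K$, by (H4). Thus $\mathsf KA\in\mathcal E$, and (2.1) gives $(\mathsf KA)_1=\bar A_2+\bar A_3$ and cyclically.

So $\mathsf K$ has range $\mathcal E$, where it is diagonalizable with eigenvalues $\pm1,\pm2$. Hence $\mathsf K$ is diagonalizable, with eigenvalues in $\{0,\pm1,\pm2\}$. Also $\pi\mathcal N(\Phi\mathbf e,0)=-\frac12\mathsf K\mathbf e=-\mathbf e$.

*Step 2: modulation and truncation.* We write $g\in\mathcal O(\nu)$ if $g$ is a trigonometric polynomial in $\theta$, of degree independent of $T$, and
$$\|\partial_t^lg\|_{H^r(\mathbb G)}\le C_{l,r}\tau^{-\nu-l}\qquad\text{for all } l,r\text{ and }2\le\tau\le T.$$
We use the same notation for amplitudes. Orders add under products. We have $\rho^{-1}\in\mathcal O(3/4)$. Multiplication by $\rho^{-1}$ raises the order by $1$, and multiplication by $\mu$ raises it by $4/3$.

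We seek
$$U(t,z,\theta,X)=W(t,z+\psi(t,X),\theta,X),\qquad W=P+h,\qquad h,\psi\in\mathcal O(3/4).$$
Fix an integer $L\ge\max(2N,\beta,3)$. Let $d_l$ be the multiplier $i^{1-l}\sigma^{(l)}(n+m\cdot\boldsymbol\xi)/l!$, defined to be zero at $(n,m)=0$. Let $[h]$ denote the mean over $(z,\theta)$, and let $\nabla=\mu(\partial_X+\psi_X\partial_z)$. Define
$$\begin{aligned}R(h,\psi)={}&(\partial_t+\psi_t\partial_z+\boldsymbol\omega\cdot\partial_\theta)W-\sum_{l=0}^Ld_l\nabla^lW-\mu^\beta\partial_X|\partial_X|^\alpha[h]\\&+(D_0+\nabla)\sum_{l=0}^LF^{(l)}(P)\frac{h^l}{l!}.\end{aligned}$$

Only finitely many $m$ occur, so $\zeta_0=n+m\cdot\boldsymbol\xi$ is bounded away from zero for $(n,m)\ne0$. The remainder in the Taylor expansion of $\sigma(\zeta_0+\mu\eta)$ to order $L$ is therefore $O(\langle\zeta_0\rangle^\beta|\mu\eta|^{L+1})$ for all $\eta$. The mode $(n,m)=0$ is treated exactly, and it is unchanged by the shift in $z$. Consequently, for large $\tau$,
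$$\mathcal R(U)=R(h,\psi)(t,z+\psi,\theta,X)+O_{H^r}(\tau^{-N}). \tag{3.1}$$

Expanding the definition of $R$ gives
$$R(h,\psi)=\mathcal L(h,\psi_t)+h_t+\mathcal N(h,\psi_t)+\mu\psi_XJ+\mathcal Q . \tag{3.2}$$
Here $J=(F(P)-d_1P)'$ is an odd function of $z$, so $\pi J=0$. The remainder $\mathcal Q$ is a finite sum of multilinear expressions in $h$ and $\psi_X$. Each of them contains

- at least three factors $h$, or
- a factor $\mu$ and a factor $h$, or
- a factor $\mu^2$ and a factor $\psi_X$.

*Step 3: the first terms.* By (a), we can choose $(h_*,c_*)$ with $\pi h_*=0$ and
$$\mathcal L(h_*,c_*)=-\Phi\mathbf e-\mathcal N(\Phi\mathbf e,0).$$
Set
$$h=\Phi(\rho^{-1}\mathbf e+A^{(1)}+A^{(2)})+\rho^{-2}h_*,\qquad\psi=c_0\rho^{-1},$$
where
$$A^{(1)}=\mu X\rho^{-1}(B_1+B_1'\log\rho),\qquad A^{(2)}=\rho^{-2}(B_2+B_2'\log\rho).$$
The constant vectors $B_1,B_1',B_2'\in\mathcal E$ and $B_2\in\pi\mathcal P$ are chosen below, and $c_0=c_*+c(B_2)$. With this choice of $c_0$ we have $\mathcal L(h,\psi_t)=\rho^{-2}\mathcal L(h_*,c_*)$.

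The nonlocal term of $R$ lies in $\mathcal O(10/3)$, because $\beta>2$. The rest of $R$ is a finite sum of monomials $\mu^iX^j\rho^{-n}\log^l\rho$, with coefficients in $\mathcal P$ and $n-j/2\ge1/2$. Give such a monomial the *weight* $\frac43i+n-\frac j2$. By scaling in $X$, it belongs to $\mathcal O(\nu)$ for every $\nu<\text{weight}-\frac14$.

The weights in $h$ are $1,\frac{11}6,2$. The operator $\partial_t$ adds $1$ to the weight, and $\mu\partial_X$ adds $\frac{11}6$. Hence the only weights below $\frac{11}3$ in $R$ are $2,\frac{17}6,3$.

The terms of weight $2$ cancel by the choice of $(h_*,c_*)$. Applying $\pi$ to the terms of weight $\frac{17}{6}$ and $3$ gives, respectively,
$$(\partial_t-\rho^{-1}\mathsf K)A^{(1)}-\mu X\rho^{-2}g_1,\qquad(\partial_t-\rho^{-1}\mathsf K)A^{(2)}-\rho^{-3}g_2 .$$
The vectors $g_1,g_2$ do not depend on the $B$'s or on $L$. Moreover $g_1\in\mathcal E$, since it comes from terms linear in $\Phi\mathbf e$.

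Both expressions vanish if
$$(n-\mathsf K)B_n'=0,\qquad(n-\mathsf K)B_n-B_n'=g_n\qquad(n=1,2).$$
Since $\mathsf K$ is diagonalizable with range $\mathcal E$, these equations have solutions of the required form. In particular, $c_0$ is independent of $N$. We have now proved the following statement for $\nu=7/3$:
$$h-\rho^{-1}\Phi\mathbf e\in\mathcal O(\tfrac32),\quad\psi-c_0\rho^{-1}\in\mathcal O(\tfrac43),\quad R\in\mathcal O(\nu),\quad\pi R\in\mathcal O(\nu+1). \tag{3.3}$$

*Step 4: induction.* Assume (3.3) with $\nu\ge7/3$. We improve $\nu$ to $\nu+\frac13$.

By (a), solve $\mathcal L(h^\sharp,c^\sharp)=-(R-\Phi\pi R)$ with $\pi h^\sharp=0$ and $h^\sharp,c^\sharp\in\mathcal O(\nu)$. Put
$$g=-\pi R-\rho^{-1}\pi\mathcal N'(h^\sharp,c^\sharp)\in\mathcal O(\nu+1),\qquad A(t)=\int_{-T}^t\Big(\frac{\rho(t')}{\rho(t)}\Big)^{\mathsf K}g(t')\,dt' .$$
Then $A_t-\rho^{-1}\mathsf KA=g$.

With $\tau'=-t'$, we have $1\le\rho(t')/\rho(t)\le\tau'/\tau$, and all $X$-derivatives of $\log\rho$ are bounded. So the kernel and its $X$-derivatives are $O((\tau'/\tau)^2)$. Since $\nu>2$, we obtain $A\in\mathcal O(\nu)$; time derivatives are estimated from the equation.

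Add to $h$ and $\psi$ the corrections
$$\delta h=h^\sharp+\Phi A\in\mathcal O(\nu),\qquad\delta\psi=\int_{-T}^t(c^\sharp+c(A))\,dt'\in\mathcal O(\nu-1).$$
The first two properties in (3.3) are preserved. In particular, multiplication by the old or the new $h$ raises the order by $1$.

By the description of $\mathcal Q$, its change lies in $\mathcal O(\nu+\frac43)$. The change in $\mathcal N$ is $\rho^{-1}\mathcal N'(\delta h,\delta\psi_t)+\mathcal O(\nu+\frac32)$. So (3.2) gives
$$R_{\rm new}=\big[\Phi\pi R+\delta h_t+\rho^{-1}\mathcal N'(\delta h,\delta\psi_t)\big]+\mu\,\delta\psi_XJ+\mathcal O(\nu+\tfrac43).$$
The bracket lies in $\mathcal O(\nu+1)$, and $\pi$ annihilates it by the equation for $A$. The next term lies in $\mathcal O(\nu+\frac13)$, and $\pi$ annihilates it because $\pi J=0$. This proves (3.3) with $\nu+\frac13$.

After finitely many steps $\nu\ge N$, and (3.1) gives the bound on $\mathcal R(U)$. Finally, Taylor's formula gives $U=P+h+\psi P'+O_{H^r}(\tau^{-3/2})$, which gives the bound on $U$. ∎

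## 4. The exact solution: proof of Theorem C

### 4.1 Norms

Fix an integer $j$ with $s:=j\beta>\alpha+5$. Let $\vartheta=(\zeta,m,\eta)$, which is comparable in size to $(n,m,\eta)$. Define
$$\mathcal W(\vartheta)^2=\langle\zeta\rangle^\alpha\big(\langle\zeta\rangle^{2s}+\langle(m,\eta)\rangle^{2s}\big),\qquad\|g\|_Y=\|\mathcal Wg\|_{L^2},\qquad\|g\|_B=\|\langle\vartheta\rangle^{s+2\beta}\hat g\|_{L^1}.$$

**Lemma 4.1.** *Let $\|q\|_*=\min(\|q\|_Y,\|q\|_B)$. Then*
$$\|qg\|_Y+\|\langle D\rangle^{-1}(qDg)\|_Y\lesssim\|q\|_*\|g\|_Y .$$
*If $q$ is real, then*
$$|\operatorname{Re}\langle\mathcal Wg,\mathcal W(qDg)\rangle|\lesssim\|q\|_*\|g\|_Y^2 .$$
*If $\hat\gamma$ is supported in $|\zeta|\le\frac12$, then $\|[\mathcal D,\gamma]Z\|_Y\lesssim\|Z\|_B\|D\gamma\|_Y$.*

**Proof.** Let $\vartheta$ and $\vartheta'$ be the frequencies of $q$ and $g$. We use Peetre's inequality and $|\nabla_\vartheta\mathcal W|\lesssim\mathcal W/\langle\zeta\rangle$. The bilinear symbols of $\mathcal W(qg)$, $\mathcal W\langle D\rangle^{-1}(qDg)$ and $[\mathcal W,q]Dg$ are then bounded by
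$$C\langle\vartheta\rangle^{\alpha+2}\mathcal W(\vartheta')\quad\text{if }|\vartheta|\le|\vartheta'|/2,\qquad C\,\mathcal W(\vartheta)\langle\vartheta'\rangle^{\alpha+2}\quad\text{otherwise.}$$
Apply Young's inequality, using $\|\langle\vartheta\rangle^{\alpha+2}\hat g\|_{L^1}\lesssim\|g\|_Y$. For real $q$, integrate by parts in $\operatorname{Re}\langle\mathcal Wg,qD\mathcal Wg\rangle$. The last claim follows from $|\sigma(\zeta+\zeta')-\sigma(\zeta)|\lesssim|\zeta'|\langle\zeta\rangle^\alpha$ for $|\zeta'|\le\frac12$. ∎

In particular, $Y$ is an algebra. Multiplication by a smooth function of $z$ is bounded on $Y$ and on $B$.

### 4.2 An energy for the linear flow

Let $M=\mathcal D-D(F'(P)\,\cdot)$. Take the Fourier transform in $(\theta,X)$. For fixed $(m,\eta)$, write $m\cdot\boldsymbol\xi+\mu\eta=n_0+\xi$ with $n_0\in\mathbb Z$ and $|\xi|\le\frac12$, and multiply the transformed function by $e^{in_0z}$. On this fiber $M$ acts as $M_\xi$.

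Let $\mathsf P$ act on each fiber by $u\mapsto\gamma(u)$. Equivalently, $\mathsf Py=\mathbf 1_{|\zeta|<1/2}(P'y)/\langle P',P'\rangle$. Write
$$\gamma=\mathsf Py,\qquad\tilde y=y-\gamma P',\qquad|||y|||^2=\|\tilde y\|_Y^2+\|D\gamma\|_Y^2 .$$
Since $P'$ is smooth and $M_\xi P'=O(\xi)$ in every $H^r$,
$$\|\mathsf Pg\|_Y\lesssim\|\langle D\rangle^{-1}g\|_Y,\qquad\|\mathsf PMy\|_Y\lesssim|||y|||. \tag{4.1}$$
Define $\mathbf S$ on each fiber by
$$\mathbf S=(M_\xi^j)^*S_\xi M_\xi^j+\langle(m,\eta)\rangle^{2s}S_\xi .$$

**Lemma 4.2.** *We have $\operatorname{Re}\langle\mathbf Sy,My\rangle=0$, $\langle\mathbf Sy,y\rangle\simeq|||y|||^2$, and*
$$|\langle\mathbf Sy,g\rangle-\langle\mathcal W\tilde y,\mathcal Wg\rangle|\lesssim|||y|||\;\|\langle D\rangle^{-1}g\|_Y. \tag{4.2}$$

**Proof.** We work on one fiber. The identity and the upper bound follow from (H1) and $M_\xi P'=O(\xi)$.

For the lower bound, note that $|\gamma(M_\xi^jy)|\lesssim\|\tilde y\|_{L^2}+|\xi\gamma|$. Ellipticity and (H1) then give
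$$\|\tilde y\|^2_{H^{s+\alpha/2}}\lesssim\|M_\xi^jy\|_{H^{\alpha/2}}^2+\|\tilde y\|_{L^2}^2+|\xi\gamma|^2\lesssim\langle S_\xi M_\xi^jy,M_\xi^jy\rangle+\langle S_\xi y,y\rangle .$$

For (4.2), write $\mathbf Sy-\mathcal W^2\tilde y=(\mathbf S-\mathcal W^2)\tilde y+\gamma\,\mathbf SP'$. Because $\alpha\ge1$, the operator $S_\xi-\langle\zeta\rangle^\alpha$ has order at most $\alpha-1$. Likewise $(M_\xi^j)^*S_\xi M_\xi^j-\langle\zeta\rangle^{2s+\alpha}$ has order at most $2s+\alpha-1$. This bounds the first term. For the second, use $\|\mathbf SP'\|_{H^r}\lesssim|\xi|\langle(m,\eta)\rangle^{2s}$. ∎

### 4.3 The error estimate

Take $U$ from Proposition 3.1, with $N$ to be chosen. Put
$$V=U-P,\qquad Z=\partial_zV,\qquad q=F'(U)-F'(P),\qquad R=\mathcal R(U).$$
The Fourier transform of $\rho^{-1}$ in $X$ is a multiple of $\tau^{-1/2}e^{-\sqrt\tau|\eta|}$. Also $V-\rho^{-1}\Theta$ and $q-\rho^{-1}F''(P)\Theta$ are $O(\tau^{-4/3})$ in every $H^r$. After increasing $\tau_0=\tau_0(N)$, we therefore have
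$$\|Z\|_B+\|DV\|_B+\|q\|_B+\|Dq\|_B\le C/\tau,\qquad\text{with } C\text{ independent of }N. \tag{4.3}$$
We may also assume that $\|V\|_Y$ is as small as we like. In the rest of this subsection, only constants marked $C_N$ depend on $N$.

Let $\chi\in C_c^\infty(\mathbb R)$ equal $1$ near $0$. Choose $X_T\ge1$ so large that
$$w(-T):=(\chi(X/X_T)-1)V(-T)$$
has $Y$-norm at most $T^{-N}$. Solve $\mathcal R(U+w)=0$ with this initial value.

This equation is a scalar conservation law plus a skew-adjoint Fourier multiplier. By the standard energy method, an $H^\infty$ solution exists and continues as long as $V+w$ stays small in $Y\subset W^{1,\infty}$. We work under the bootstrap assumption
$$\|w\|_Y\le\tau^{-2}. \tag{4.4}$$

Write $\partial=\partial_t+\boldsymbol\omega\cdot\partial_\theta$. Then
$$\partial w=Mw-D(qw)-D\mathcal F-R,\qquad\mathcal F=F(U+w)-F(U)-F'(U)w,$$
$$\partial Z=MZ-D(qU_z)+R_z .$$

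The energy of Lemma 4.2 does not control the phase $\gamma$ itself. We therefore attach the phase to the translation mode $U_z=P'+Z$ of the approximate solution. Define $y$ by
$$w=y+Z\,\mathsf Py=\tilde y+\gamma U_z .$$
For large $\tau_0$, the operator $I+Z\mathsf P$ is close to the identity on $Y$ and on $H^{s+2\beta}$. So $y$ is well defined and regular enough for the computations below.

On substituting, the terms $\gamma D(qU_z)$ cancel, and we obtain
$$\partial y+Z\,\partial\gamma=My+\mathcal G, \tag{4.5}$$
where
$$\mathcal G=[M,\gamma]Z-D(q\tilde y)-qU_zD\gamma-D\mathcal F-\gamma R_z-R .$$
Define the full energy by
$$\mathfrak e^2=\langle\mathbf Sy,y\rangle+\tau^{-2}\|\gamma\|_Y^2,\qquad\text{so that}\qquad\mathfrak e\lesssim\|w\|_Y\lesssim\tau\mathfrak e .$$

Let $\tilde q=F'(U+w)-F'(U)$. Then
$$D\mathcal F=\tilde qD\tilde y+\tilde qD(\gamma U_z)+(\tilde q-F''(U)w)DU .$$
Expanding $F$ in a power series about $P$, in the algebra $Y$, gives
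$$\|\tilde q\|_Y\lesssim\|w\|_Y,\qquad\|\tilde q-F''(U)w\|_Y\lesssim\|w\|_Y^2 .$$
For large $\tau_0$ we also have $\|D(\gamma U_z)\|_Y\lesssim\|\gamma\|_Y\lesssim\|w\|_Y$. By (4.4), $\|w\|_Y^2\lesssim\mathfrak e/\tau$. Finally, $[M,\gamma]Z=[\mathcal D,\gamma]Z-F'(P)ZD\gamma$. Lemma 4.1 and (4.3) now yield
$$\mathcal G=-(q+\tilde q)D\tilde y+\mathcal G_1,\qquad\|\mathcal G_1\|_Y+\|\langle D\rangle^{-1}\mathcal G\|_Y\lesssim\mathfrak e/\tau+C_N\tau^{-N}.$$

Apply $\mathsf P$ to (4.5) and use (4.1). The term containing $Z$ can be absorbed, so
$$\|\partial\gamma\|_Y\lesssim\mathfrak e+C_N\tau^{-N}.$$

The operator $\boldsymbol\omega\cdot\partial_\theta$ is an imaginary scalar on each fiber. Hence
$$\frac12\frac{d}{dt}\mathfrak e^2=\operatorname{Re}\langle\mathbf Sy,\mathcal G-Z\partial\gamma\rangle+\tau^{-2}\operatorname{Re}\langle\gamma,\partial\gamma\rangle_Y+\tau^{-3}\|\gamma\|_Y^2 .$$
By (4.2) and Lemma 4.1, the term $(q+\tilde q)D\tilde y$ contributes $O(\mathfrak e^2/\tau)$. For the terms $\mathcal G_1$ and $Z\partial\gamma$, we use $|\langle\mathbf Sy,g\rangle|\lesssim\mathfrak e\|g\|_Y$. We conclude that
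$$\frac{d\mathfrak e}{dt}\le\frac{K}{\tau}\,\mathfrak e+C_N\tau^{-N},\qquad\text{with } K\text{ independent of }N.$$

Now fix $N\ge K+5$. Integrating $(\tau^K\mathfrak e)'\le C_N\tau^{K-N}$ from $-T$ gives $\mathfrak e\le C_N\tau^{1-N}$. Thus $\|w\|_Y\le C_N\tau^{-3}$, which improves (4.4) if $\tau_0$ is large. The solution therefore exists and satisfies (4.4) on all of $[-T,-\tau_0]$.

### 4.4 Return to the line

Let $u$ be given by (2.2), with $U+w$ in place of $U$. Sobolev embedding on $\mathbb T^3$ gives, for integers $r\geq0$,
$$\|u-P\|_{H^r(\mathbb R)}\le C_r\,\mu^{-1/2}\|V+w\|_{H^{r+2}(\mathbb G)} .$$
At $t=-T$ the perturbation has compact support, and the right side is $O(T^{2/3}T^{-3/4})=O(T^{-1/12})$.

For $|x|\le T^{4/3}$, Proposition 3.1 and (4.4) give
$$u(t,x+2\pi)-u(t,x)=\frac2\tau\operatorname{Re}\sum_j(e^{2\pi i\xi_j}-1)\varphi_j(x)e^{i(\xi_jx+\omega_jt)}+O(\tau^{-4/3}).$$
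The six numbers $\pm\xi_j$ are distinct and nonzero modulo $1$. So the mean square of the main term over any interval of length $\ell$ is
$$\tau^{-2}\Big(2\sum_j|e^{2\pi i\xi_j}-1|^2\langle\varphi_j,\varphi_j\rangle+O(1/\ell)\Big).$$
Fix $\ell$ large, and then fix $\tau=\tau_*\ge\tau_0$ large. Translating time by $T$ proves Theorem C. ∎

## 5. The spectrum of small waves

From now on $P=P_{a,b}$. Put $\Omega_0(k)=\sigma(k)-k$, and now let $q=1-F'(P)=O(a)$. The coefficient of $a^l$ in $P$ and in $q$ contains only harmonics $|n|\le l$. At $b=0$, the profile equation gives $\hat P_{\pm2}=GF_2a^2/8+O(a^4)$, and hence
$$\hat q_{\pm1}=-\tfrac12F_2a+O(a^3),\qquad\hat q_{\pm2}=-\tfrac18(GF_2^2+F_3)a^2+O(a^4). \tag{5.1}$$

We need more than spectral stability, so we give a full proof of the following refinement of [J].

**Proposition 5.1.** *Let $\mathfrak B>0$, and let $(a,b)$ be small with $a\ne0$. Then $P$ is spectrally stable and satisfies (H1) and (H2).*

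*For $\xi\notin\mathbb Z$, the eigenvalues of $M_\xi$ are simple. They can be labeled $i\Omega(k)$, $k\in\xi+\mathbb Z$, where $\Omega$ is real analytic on $\mathbb R\setminus\mathbb Z$. Moreover $|\Omega-\Omega_0|\le C\langle k\rangle$, and $\Omega\to\Omega_0$ in $C^2_{\rm loc}(\mathbb R\setminus\mathbb Z)$ as $(a,b)\to0$.*

**Proof.**

*Step 1: away from the origin.* For an integer $n\ge1$, the equation $\Omega_0(k+n)=\Omega_0(k)$ reads $\sigma(k+n)-\sigma(k)=n$. The left side is strictly convex in $k$, with minimum $n(n/2)^\alpha$. So the only collisions are among the wave numbers $-1,0,1$.

By a Neumann series, the spectrum of $M_\xi$ lies in the discs
$$|\lambda-i\Omega_0(k)|\le\|q\|_\infty|k|,\qquad k\in\xi+\mathbb Z. \tag{5.2}$$
Let $|\xi|\le\frac12$. The gaps between the centers grow like $|k|^\alpha$. So for small $a$, each disc with $k=\xi+n$, $|n|\ge2$, is disjoint from all the others, uniformly in $\xi$. Given $\xi_0>0$, the same holds for $|n|\le1$ when $|\xi|\ge\xi_0$ and $a$ is small.

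By homotopy in $q$, an isolated disc contains exactly one simple eigenvalue. By symmetry, that eigenvalue is imaginary. Let $\Pi_\xi$ be the Riesz projection onto the three eigenvalues with $|n|\le1$.

*Step 2: near the origin.* For $\xi\neq0$, the number $i\xi v$ is an eigenvalue if and only if the matrix $(\lambda_n\delta_{nl}+\hat q_{n-l})$ has a kernel, where
$$\lambda_n=|n+\xi|^\alpha-1-\frac{\xi v}{n+\xi}\quad(n\ne0),\qquad\lambda_0=y-1-v,\qquad y=|\xi|^\alpha .$$
Treat $y$ as an independent variable, and work near the base point $v=\alpha$, $(\xi,y,a,b)=0$. There the block $n,l\ne\pm1$ is invertible. Its Schur complement is analytic in all variables and even in $a$. By the symmetry $n\mapsto-n$, it has the form
$$\begin{pmatrix}\mathsf A(\xi)&\mathsf B(\xi)\\\mathsf B(\xi)&\mathsf A(-\xi)\end{pmatrix},\qquad\mathsf A=\lambda_1+a^2\mathsf A_1,\qquad\mathsf B=a^2\mathsf B_1,$$
with $\mathsf B$ even in $\xi$.

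At $\xi=0$, the full matrix annihilates $P'$ for all $y$ and $v$. Therefore $\mathsf A(0)=\mathsf B(0)$. Also $\mathsf B=\hat q_2-\hat q_1^2/\lambda_0+O(a^4)$. So (5.1) gives $\mathsf A_1=\mathsf B_1=\mathfrak B/8$ at the base point.

The determinant is even in $\xi$ and vanishes at $\xi=0$. It therefore equals $\xi^2\Delta$ with $\Delta$ analytic. We have
$$\lambda_{\pm1}=\pm(\alpha-v)\xi+\big(\tfrac12\alpha(\alpha-1)+v\big)\xi^2+O(\xi^3).$$
Hence $\Delta=-(v-\alpha)^2$ at $(\xi,y,a,b)=0$, while
$$\Delta|_{v=\alpha}=\Big(\frac{\alpha^2\beta^2}4+o(1)\Big)\xi^2+\Big(\frac{\alpha\beta\,\mathfrak B}8+o(1)\Big)a^2>0 .$$
So $\Delta$ has two real roots $v_-<\alpha<v_+$ close to $\alpha$. This holds for $|\xi|\le\xi_0$, with $\xi_0$ independent of small $(a,b)$. For fixed $a\ne0$, the two roots are separated uniformly in $\xi$.

The trace of $M_\xi\Pi_\xi$ is imaginary and $C^1$. It vanishes at $\xi=0$, because $M_0$ anticommutes with reflection. Its quotient by $i\xi$ therefore tends to
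$$\Omega_0'(-1)+\Omega_0'(0)+\Omega_0'(1)=2\alpha-1\qquad\text{as }(\xi,a,b)\to0 .$$
So the third eigenvalue is $i\xi v_3$, with $v_3$ real and close to $-1$. Letting $\xi\to0$ gives (H2). The statements about $\Omega$ follow from (5.2) and the analytic perturbation theory of simple eigenvalues.

*Step 3: the symmetrizer.* The rescaling used here follows [R, ARS]. Fix $(a,b)$. Since $\sigma\in C^2$, the $\Pi_\xi$ form a $C^2$ family of smoothing operators.

From $L_\xi M_\xi=-M_\xi^*L_\xi$ we get $L_\xi\Pi_\xi=\Pi_\xi^*L_\xi$. Thus $L_\xi(I-\Pi_\xi)$ defines a conserved symmetric form. This form is equivalent to $\|(I-\Pi_\xi)u\|^2_{H^{\alpha/2}}$, by perturbation from $a=0$, where only $|n+\xi|\ge\frac32$ occurs. We take
$$S_\xi=L_\xi(I-\Pi_\xi)+S_\xi',$$
where $S'_\xi$ is a conserved form in $\Pi_\xi u$. For $\xi$ bounded away from zero, let $\langle S_\xi'u,u\rangle$ be the sum of the squared $L^2$ norms of the three eigenprojections of $u$.

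Near $\xi=0$, take a basis $g_1=P',g_2,g_3$ of $\operatorname{Ran}\Pi_0$, and write $\Pi_\xi u=\sum\ell_i(u)\Pi_\xi g_i$. Choose $g_2,g_3$ so that $\ell_2=\langle1,\cdot\rangle$ and $\ell_3=\langle P,\cdot\rangle$ at $\xi=0$. Let $\mathsf M(\xi)$ be the $C^2$ matrix of $M_\xi$ in this basis.

The first column and the last two rows of $\mathsf M(0)$ vanish. For $l=2,3$, parity gives
$$\mathsf M_{l1}'(0)=\ell_l\big(i(\beta\Lambda^\alpha-F'(P))P'\big)=0 .$$
With $\mathsf D=\operatorname{diag}(\xi,1,1)$, the matrix $(i\xi)^{-1}\mathsf D\mathsf M\mathsf D^{-1}$ is therefore bounded. Its eigenvalues $v_\pm,v_3$ are real and uniformly separated, so its eigenprojections $p_i$ are bounded. Set
$$\langle S'_\xi u,u\rangle=\sum_i|p_i\mathsf D\ell(u)|^2\simeq\xi^2|\ell_1|^2+|\ell_2|^2+|\ell_3|^2 .$$
This form is conserved.

Since $\Pi_\xi P'=P'+O(\xi)$, we obtain $S_\xi P'=O(\xi)$ in every $H^r$, and
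$$\langle S_\xi u,u\rangle\simeq\|u-\ell_1(u)P'\|^2_{H^{\alpha/2}}+\xi^2|\ell_1(u)|^2 .$$
We may replace $\ell_1$ by $\gamma$ here, because
$$\ell_1(u)-\gamma(u)=-\gamma\big(u-\ell_1(u)P'\big)=\ell_1\big(u-\gamma(u)P'\big)+O(\xi)\gamma(u).$$
Finally, $S_\xi-L_\xi$ is uniformly smoothing. This proves (H1). ∎

## 6. The resonant triads at zero amplitude

Consider the resonance
$$k_1+k_2+k_3=2,\qquad k_1^\beta+k_2^\beta+k_3^\beta=2,\qquad k_j>0. \tag{6.1}$$
It implies that the frequencies $\omega_j=\Omega_0(k_j)$ sum to zero. Write
$$k_{1,2}=1+x_{1,2},\qquad x_{1,2}=\pm s-w/2,\qquad k_3=w .$$
The implicit function theorem gives an even $C^2$ solution $w(s)=\alpha s^2+O(s^4)$, which is analytic on an interval $(0,s_0)$.

Put $\mathbf k=(k_1,k_2)$. For small $s_0$ we have, on $(0,s_0)$,
$$\det(\mathbf k',\mathbf k'')\ne0,\qquad\det(\mathbf k',\boldsymbol\omega')=k_1'k_2'\big(\Omega_0'(k_2)-\Omega_0'(k_1)\big)\ne0. \tag{6.2}$$

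Define
$$H_j=\frac{k_j-1}{\sigma(k_j-1)-\sigma(k_j)+1},\qquad K_j=\frac{k_j-2}{\sigma(k_j-2)-\sigma(k_j)+2},$$
$$\Sigma_1=G+\sum_j(2H_j+K_j),\qquad\Sigma_2=\sum_jK_j(G+2H_j)+2\sum_{i<j}H_iH_j .$$
The *five-wave coefficient* is
$$\mathcal T(s)=F_4+F_2F_3\Sigma_1+F_2^3\Sigma_2 .$$

**Lemma 6.1.** *Under the hypotheses of Theorem B, $\mathcal T\not\equiv0$.*

**Proof.** We first show that $\mathcal T\to\mathcal T_0$ as $s\to0$. Expanding (6.1), and using $w^\beta=o(w^2)$, gives
$$\frac1{\alpha s^2}=\frac1w+\frac\alpha4-\frac{\alpha-1}2+\frac{(\alpha-1)(\alpha-2)}{12\alpha}+o(1).$$
For $j=1,2$ we have
$$\frac1{H_j}=|x_j|^\alpha-\frac{(1+x_j)^\beta-1}{x_j},\qquad\beta K_j=\frac{1-x_j}{\alpha x_j^2}-\frac{(\alpha-1)(\alpha-2)}{12\alpha}+o(1).$$
Also $x_1^{-2}+x_2^{-2}=2s^{-2}+\frac32\alpha^2+o(1)$ and $x_1^{-1}+x_2^{-1}=\alpha+o(1)$. It follows that
$$\beta(K_1+K_2)=\frac2w+\alpha+o(1),\qquad\beta(K_1-K_2)\sim\frac{2(\alpha-1)}{\alpha s},\qquad\beta H_{1,2}=-1\pm\frac{\alpha s}2+o(s).$$
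For $j=3$, direct expansion gives
$$\beta H_3=-\frac1w+1-\frac\alpha2+o(1),\qquad K_3=G+\tfrac12(\beta G^2+\alpha G)w+o(w).$$

Thus $\Xi:=K_1+K_2+2H_3\to2/\beta$, and $\Sigma_1\to2(G-1/\beta)$. Moreover
$$\Sigma_2=(G+H_1+H_2)\Xi+GK_3+2(K_3-G)H_3+(H_1-H_2)(K_1-K_2)+2H_1H_2 .$$
Taking the limit term by term,
$$\Sigma_2\to-\frac{2E}\beta+G^2-\Big(G^2+\frac{\alpha G}\beta\Big)+\frac{2(\alpha-1)}{\beta^2}+\frac2{\beta^2}=\frac{\alpha-2}\beta E .$$
So $\mathcal T\to\mathcal T_0$, which settles the case $\mathcal T_0\ne0$.

Now let $\alpha>2$ and $F_2\neq0$. Define $\mathcal T^\flat$ by deleting $w^\beta$ from (6.1), $H_3$ and $K_3$, and deleting $|x_j|^\alpha$ from $1/H_1$ and $1/H_2$. Then $\mathcal T^\flat$ is even and meromorphic near $s=0$.

Deleting $w^\beta$ changes each $H_j$ and $K_j$ by a relative amount $O(s^{2\alpha})$. Every term of $\mathcal T$ is $O(s^{-2})$, so the effect on $\mathcal T$ is $O(s^{2\alpha-2})=o(s^\alpha)$.

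Restoring $|x_j|^\alpha$ changes $H_{1,2}$ by
$$-H_j^2|x_j|^\alpha+O(s^{2\alpha})=-\beta^{-2}s^\alpha\Big(1\mp\tfrac12\alpha(\alpha+2)s+O(s^2)\Big).$$
We have $\partial\mathcal T/\partial H_j=2F_2F_3+2F_2^3Y_j$, where $Y_j=K_j+H_3+H_{3-j}$ for $j=1,2$. By the expansions above, $Y_1+Y_2\to0$ and $Y_1-Y_2\sim2(\alpha-1)/(\alpha\beta s)$. Therefore
$$\mathcal T-\mathcal T^\flat=\frac{2F_2}{\beta^2}\Big(\frac{(\alpha+2)(\alpha-1)}\beta F_2^2-2F_3\Big)s^\alpha+o(s^\alpha).$$
The bracket is positive, since $\mathfrak B>0$ implies $2F_3<4F_2^2/\beta$. If $\mathcal T\equiv0$, then the even meromorphic function $\mathcal T^\flat$ vanishes to order exactly $\alpha$. This forces $\alpha$ to be an even integer. ∎

**Lemma 6.2.** *Let $m\in\mathbb Z^2\setminus\mathcal K_0$ and $n\in\mathbb Z$. Then $\Omega_0(m\cdot\mathbf k+n)=m\cdot\boldsymbol\omega$ holds for at most countably many $s\in(0,s_0)$.*

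**Proof.** The equation reads $\sigma(\kappa)=g$, where
$$\kappa=m\cdot\mathbf k+n,\qquad g=m_1k_1^\beta+m_2k_2^\beta+n .$$
By (6.2), $\kappa$ is not constant. If the equation has uncountably many solutions, then by analyticity it holds on a whole component of $\{\kappa\ne0\}$.

Suppose the left endpoint $s_1$ of this component is positive. Then $\kappa=g=g'=0$ at $s_1$, so $\kappa'(s_1)\neq0$ by (6.2). Thus $\beta$ is the order of vanishing of the analytic function $g$, and is an integer. Then $\kappa^{2\beta}=g^2$ on all of $(0,s_0)$. So whether or not $s_1>0$, we have $|\kappa|^\beta=|g|$ for all small $s$.

Put $\kappa_0=m_1+m_2+n$, $d=m_1-m_2$ and $e=-(m_1+m_2)/2$. Then
$$\kappa=\kappa_0+ds+ew,\qquad g=\kappa_0+\tfrac d2(k_1^\beta-k_2^\beta)+ew^\beta,$$
where
$$\tfrac12(k_1^\beta-k_2^\beta)=\beta s-\tfrac16\alpha\beta(2\alpha+1)s^3+O(s^4).$$
Letting $s\to0$ gives $\kappa_0\in\{0,\pm1\}$.

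If $\kappa_0=0$, the terms of order $s$ give $d=0$. Then $|e|^\beta=|e|$, so $m\in\{0,\pm e_3\}$.

If $\kappa_0=1$, then $\kappa^\beta=g$. The terms of order $s^2$ give $e=-d^2/2$, and those of order $s^3$ then give $d^3=d$. So $m\in\{0,e_1,e_2\}$. The case $\kappa_0=-1$ follows by changing signs.

In every case $m\in\mathcal K_0$, a contradiction. ∎

## 7. Proofs of Theorems B and A

### Proof of Theorem B

By Theorem C and Proposition 5.1, it remains to verify (H3) and (H4).

*The triads.* By Lemma 6.1, there is a compact interval $I_0\subset(0,s_0)$ on which $\mathcal T\ne0$. Let $I_1$ be its middle third. We may assume that $s_0$ is so small that $k_j\notin\mathbb Z$ and $\partial_w\sum_j\Omega_0(k_j)\neq0$ on $I_0$.

For small $(a,b)$, the implicit function theorem gives an analytic function $w(s)$ on $I_0$ with $\sum_j\Omega(k_j)=0$. It is $C^2$-close to the function of Section 6. Put
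$$\omega_j=\Omega(k_j),\qquad(\xi_1,\xi_2,\xi_3)=(k_1,k_2,k_3-2).$$
Both determinants in (6.2) stay bounded away from zero. In particular, $1,\xi_1,\xi_2$ are rationally independent for all but countably many $s$.

*The coupling.* Write the $j$-th Bloch wave as $\sum_nc_{j,n}e^{i(k_j+n)x}$ with $c_{j,0}=1$. Its action tends to $1/k_j>0$ as $(a,b)\to0$.

At $b=0$, the eigenvalue equation and (5.1) give, to leading order in $a$,
$$c_{j,-1}=\frac a2F_2H_j,\qquad c_{j,-2}=\frac{a^2}8K_j\big(2F_2^2H_j+GF_2^2+F_3\big).$$
To leading order, the Fourier coefficients of $F''(P)$ of index $0,-1,-2$ are
$$F_2,\qquad \frac a2F_3,\qquad \frac{a^2}8(GF_2F_3+F_4).$$
Since $\sum k_j=2$, the constant $\Gamma$ is the sum of the products of these coefficients whose indices add up to $-2$. Products containing a positive index are $o(a^2)$. Summing the others gives
$$\Gamma=\frac{a^2}8\big(\mathcal T(s)+o(1)\big)\qquad\text{as }(a,b)\to0,$$
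uniformly on $I_0$. Here we used that $\Gamma/a^2$ is analytic in $(a,b)$. So (H3) holds for all but countably many $s\in I_0$.

It remains to choose $s$ so that (H4) holds. Simplicity follows from Proposition 5.1. A nonzero $m$ belongs to $\mathcal K$ exactly when
$$\Omega(\kappa)=m\cdot\boldsymbol\omega\qquad\text{for some }\kappa=m\cdot\mathbf k+n,\quad n\in\mathbb Z. \tag{7.1}$$
The constants in the next three steps are uniform in small $(a,b)$.

*Large wave numbers.* Suppose that $m$ and $m\pm e_j$ both satisfy (7.1), with wave numbers $\kappa$ and $\tilde\kappa$. Then
$$|\kappa-\tilde\kappa|\ge\operatorname{dist}(k_j,\mathbb Z)\ge c,\qquad|\Omega(\kappa)-\Omega(\tilde\kappa)|\le C .$$
Let $\kappa_*=\max(|\kappa|,|\tilde\kappa|)$. If $\kappa_*$ is large, then $|\Omega_0(\kappa)-\Omega_0(\tilde\kappa)|\gtrsim\kappa_*^\alpha$. On the other hand, replacing $\Omega_0$ by $\Omega$ changes this difference by only $O(\kappa_*)$. Since $\alpha>1$, we get $\kappa_*<n_0$ for a fixed integer $n_0$.

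It therefore suffices to exclude (7.1) for $m\notin\mathcal K_0$ and $|\kappa|<n_0$.

*Large $m$.* We claim that there is $m_0$ such that, for $|m|>m_0$, equation (7.1) with $|\kappa|<n_0$ holds for only countably many $s\in I_1$.

If not, then for some $n$ and some integer $l$ with $|l|\le n_0$, it holds identically on a component $\mathcal J$ of
$$\{s\in\operatorname{int}I_0:\ l<\kappa(s)<l+1\}$$
that meets $I_1$. By (6.2), the plane curve $s\mapsto(\kappa,m\cdot\boldsymbol\omega)$ has speed at least $c|m|$. Its acceleration is at most $C|m|$. Over $\mathcal J$, it lies on a bounded part of the graph of $\Omega$. Hence $|\mathcal J|\lesssim1/|m|$ for large $|m|$, and the closure of $\mathcal J$ lies in the interior of $I_0$.

Differentiating (7.1) shows that $\kappa'\neq0$ on $\mathcal J$, since otherwise the speed would vanish. So $\kappa$ maps $\mathcal J$ onto $(l,l+1)$. The whole graph of $\Omega$ over $(l,l+1)$ therefore lies within $C|m||\mathcal J|^2\lesssim1/|m|$ of a straight line.

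But the points of this graph over $l+\frac14$, $l+\frac12$ and $l+\frac34$ are close to the corresponding points on the graph of $\Omega_0$. Those points are not collinear, because $\Omega_0$ is strictly convex or strictly concave on $(l,l+1)$. For large $m_0$ this is a contradiction, and the claim follows.

*Bounded $m$.* By Lemma 6.2, there is an interior point $s_*$ of $I_1$ at which, for $a=b=0$, no $m\notin\mathcal K_0$ is resonant. Consider the finitely many such $m$ with $|m|\le m_0$. By (5.2), they remain nonresonant for all $s$ in a fixed neighborhood of $s_*$ and all small $(a,b)$.

For each small $(a,b)$ with $a\ne0$, choose $s$ in that neighborhood, outside the countable exceptional sets above. Then (H3) and (H4) hold. ∎

### Proof of Theorem A

For $f=u^{p+1}$, put $\lambda=(p-1)/(p+1)$. Then
$$F_2=p+1,\qquad F_3=\lambda F_2^2,\qquad F_4=\tfrac12\lambda(3\lambda-1)F_2^3 .$$
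The condition $1\le p<p^*(\alpha)$ is equivalent to $0\le\lambda<E$, so $\mathfrak B>0$. Substitution gives
$$\frac{\mathcal T_0}{F_2^3}=\frac\lambda2\Big(1+G-\frac4\beta\Big)+(E-\lambda)\Big(1-\frac3\beta-\frac{3\lambda}2\Big).$$
There are four cases.

- **$1<\alpha\le2$.** The concave function $1-2^{-\alpha}$ equals $\beta/4$ at $\alpha=1$ and $\alpha=2$, so it is at least $\beta/4$ between them. Hence $1+G\le4/\beta$, and the first term is nonpositive. The second term is negative unless $\alpha=2$ and $\lambda=0$, which is KdV.
- **$\alpha=4$.** The expression equals $\frac32\lambda^2-\frac{23}{30}\lambda+\frac2{15}$, which has negative discriminant.
- **$\alpha\ge6$.** The first term is nonnegative. The second is positive, because $\lambda<2/\beta$ and $\beta\ge7$.
- **All other $\alpha>2$.** Here $\alpha$ is not an even integer, and $F_2\ne0$.

In each case Theorem B applies. ∎
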